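\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\code}{\mathcal{C}}
\newcommand{\Vor}{\mathcal{V}}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
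\newtheorem*{example}{Example}

\title{The Capacity of Lattice Decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A lattice decoder returns the lattice point nearest to the received signal and ignores the power constraint. On the Gaussian channel with signal-to-noise ratio $A$ it achieves the rate $\frac12\log A$, and Loeliger conjectured in 1997 that it can do no better. We determine its capacity at every signal-to-noise ratio: it is $\frac12\log A$ for $A\geq\e$ and $A/(2\e)$ for $A\leq\e$. The conjecture therefore holds exactly when $A\geq \e$. We also find the exact exponent of correct decoding at all rates above capacity. As Fageot, Fallah, and Horel~\cite{FFH} do for Lévy processes, we compare the entropy of a Wiener process reduced modulo the lattice with that of its self-similar local limit. We prove that its Rényi entropy of order $p\in(0,2]$ at time $s\,p^{1/(1-p)}$ is non-decreasing in $p$. The same theorem identifies $\e$ as the optimal constant in the comparison of uniform and total variation mixing on flat tori.
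\end{abstract}

\section{Introduction}\label{sec:intro}

Lattices play for the Gaussian channel the role that linear codes play for discrete channels. A codebook is obtained by selecting finitely many points of a shifted lattice. The receiver can then round its observation to the nearest point of the whole lattice, without regard to which points were selected. This rule is called \emph{lattice decoding}. It retains the translation symmetry of the lattice, and its error probability does not depend on the codeword.

Specifically, a codeword $x$ is taken from a finite subset $\code$ of a shifted lattice $\Lambda+a\subset\R^n$, and the receiver observes $x+Z$ with $Z\sim\mathcal N(0,\sigma^2I_n)$. The codewords have average energy at most $nA\sigma^2$, where $A>0$ is the signal-to-noise ratio. The rate is $\frac1n\log|\code|$, all logarithms being natural. An unrestricted decoder achieves Shannon's capacity $\frac12\log(1+A)$. Lattice decoding is known to achieve $\frac12\log A$~\cite{deBuda,Poltyrev,Loeliger}, and Loeliger~\cite{Loeliger} conjectured that this is the highest rate it can achieve.

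The conjecture rests on a volume computation. A lattice that resists the noise must have covolume at least about $(2\pi\e\sigma^2)^{n/2}$, and the ball of radius $\sigma\sqrt{nA}$ has volume about $(2\pi\e A\sigma^2)^{n/2}$. The ratio is $A^{n/2}$. However, a ball may contain exponentially more lattice points than this ratio predicts. Our goal is to find how many it can contain when the lattice is decodable.

\subsection{Contributions: the Exact Limits of Lattice Decoding}

The answer is expressed through the function
\begin{equation}\label{eq:C}
C(A)=\begin{cases} A/(2\e) & \text{if } 0\leq A\leq \e,\\[2pt] \frac12\log A & \text{if } A\geq \e,\end{cases}
\end{equation}
which is the least concave majorant of $\max\{0,\frac12\log A\}$. We obtain the following results.

\begin{itemize}
\item \emph{The capacity of lattice decoding.} The capacity equals $C(A)$ for every $A>0$ (Theorem~\ref{theo:capacity}). More precisely, every code that is decoded correctly with probability $\e^{-\ell}$ satisfies
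\[
\log|\code|\leq nC(A)+\sqrt{2n\ell}+\ell .
\]
Loeliger's conjecture is thus true for $A\geq\e$ and false for $A<\e$. The failure below $\e$ comes from time sharing and is elementary. The substance of the result is the converse, which shows that nothing improves on time sharing. We also determine the exact exponent of correct decoding at every rate above $C(A)$, and the capacity of parallel channels.

\item \emph{A monotonicity theorem for the entropy.} Let $W$ be a Wiener process in $\R^n$ and let $h_p$ denote the Rényi entropy. For every lattice $\Lambda$ and every $s>0$, the function
\[
p\longmapsto h_p\big(W_{s\,p^{1/(1-p)}}\bmod\Lambda\big)
\]
is non-decreasing on $(0,2]$ (Theorem~\ref{theo:monotone}). The time change is optimal for every lattice. All of our converse bounds follow from this statement.

\item \emph{The optimal mixing constant for flat tori.} For each $c>\e$, the total variation distance to equilibrium of $W_t\bmod\Lambda$ controls the uniform distance at time $ct$, independently of the lattice and of the dimension. This fails for each $c<\e$ (Theorem~\ref{theo:mixing}).
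\end{itemize}

\subsection{Related Work}

\paragraph*{Lattice Codes \& Their Decoders.}
The rate $\frac12\log A$ goes back to de Buda~\cite{deBuda}. It was derived from the Minkowski--Hlawka theorem by Poltyrev~\cite{Poltyrev} and Loeliger~\cite{Loeliger}, whose argument we use for achievability. Lattice codes reach $\frac12\log(1+A)$ if the decoder is changed. Urbanke and Rimoldi~\cite{UR} restrict the search to the codebook, while Erez and Zamir~\cite{EZ} use dithering and rescale the observation before rounding it. Those results leave open the performance of the unmodified decoder, which is our subject. To our knowledge, the best published upper bound on its capacity is Shannon's.

\paragraph*{Entropy \& Lévy Processes.}
Fageot, Fallah, and Horel~\cite{FFH} measure a Lévy process by the entropy of its marginals. Their key step is to rescale the process so that its self-similar local limit has constant entropy, and then to control the entropy through the integral of the characteristic function. We make a similar comparison for the Lévy process $W\bmod\Lambda$, whose local limit is $W$, and let the order of the entropy vary with time. The curves on which the entropy of the local limit is constant turn out to be curves of monotonicity at all times. They end at the sum of the characteristic function over the dual lattice, so that here the entropy controls the Fourier side. We borrow the focus on the entropy of marginals from~\cite{FFH}, but none of our proofs depends on a theorem of that paper.

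\paragraph*{Theta Series \& Smoothing.}
Chung, Dadush, Liu, and Peikert~\cite{CDLP} bounded the theta series of a lattice by the inverse of the probability of correct decoding. Their inequality is the limit $p\to0$ of Corollary~\ref{cor:theta}, whereas the capacity is governed by the limit $p\to1$. On the dual side, Saloff-Coste~\cite[Problem 11]{SC} asked whether the $L^1$ and $L^2$ mixing times of flat tori are comparable. Dadush and Regev~\cite{DR} reduced a comparison up to polylogarithmic factors in $n$ to the reverse Minkowski theorem, which was then proved by Regev and Stephens-Davidowitz~\cite{RSminkowski}. For random lattices, the gap between the two notions of mixing was found in~\cite{DDRT,LLB}. We show that this gap is the largest possible.

\paragraph*{Functional Inequalities.}
Differentiating a norm along a curve of exponents and times is the method of Gross~\cite{Gross}. Salez~\cite{Salez} proved a differential inequality between entropy and varentropy for non-negatively curved diffusions, and the limit $p\to1$ of Proposition~\ref{prop:lsi} improves it by a factor of two on flat tori. The constant in that proposition is the one found by Fathi, Indrei, and Ledoux~\cite{FIL} for centered measures satisfying a Poincaré inequality. We do not have such an inequality for our measures. The new ingredient that replaces it is a decomposition into strongly log-concave measures, each symmetric about a point of $\frac12\Lambda$. Products of two lattice Gaussians were used in a related way in~\cite{RSgauss}.

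\subsection{Outline}

Section~\ref{sec:lattices} collects the facts we need on lattices and on the wrapped Wiener process. Lattice codes are defined in Section~\ref{sec:codes}, where their size is bounded by a theta series. We prove the monotonicity theorem in Section~\ref{sec:main} and apply it to decoding and mixing in Section~\ref{sec:applications}. Section~\ref{sec:discussion} discusses the results. Three auxiliary proofs, which follow known arguments, are placed in the appendices.

\section{Lattices and the Wrapped Wiener Process}\label{sec:lattices}

\subsection{Lattices}

All lattices have full rank. For a lattice $\Lambda\subset\R^n$, we write $\det\Lambda$ for its covolume, $\Lambda^*$ for its dual, and
\[
\Vor=\{z\in\R^n: |z|\leq|z-v|\text{ for all }v\in\Lambda\}
\]
for its Voronoi cell. Let $\gamma_t(z)=(2\pi t)^{-n/2}\e^{-|z|^2/(2t)}$. The \emph{theta series} and the \emph{success probability} of $\Lambda$ are
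\[
\theta_\Lambda(s)=\sum_{v\in\Lambda}\e^{-|v|^2/(2s)}
\qquad\text{and}\qquad
S_\Lambda(\sigma^2)=\int_{\Vor}\gamma_{\sigma^2}(z)\rd z .
\]

Our examples come from Siegel's mean value theorem~\cite{Siegel}, in the following form. If $n\geq2$, $D>0$, and $\varphi:\R^n\to[0,\infty)$ is continuous and integrable, then some lattice $\Lambda$ of covolume $D$ satisfies
\begin{equation}\label{eq:siegel}
\sum_{v\in\Lambda\setminus\{0\}}\varphi(v)\leq\frac1D\int_{\R^n}\varphi .
\end{equation}

\subsection{The Wrapped Wiener Process}

We equip the torus $\T=\R^n/\Lambda$ with Lebesgue measure, of total mass $\det\Lambda$, and identify functions on $\T$ with periodic functions on $\R^n$. Let $W$ be a standard Wiener process in $\R^n$. The \emph{wrapped Wiener process} $X_t=W_t\bmod\Lambda$ is a Lévy process on $\T$. By Poisson summation, its density at time $t>0$ is
\begin{equation}\label{eq:density}
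f_t(x)=\sum_{v\in\Lambda}\gamma_t(x-v)=\frac1{\det\Lambda}\sum_{w\in\Lambda^*}\e^{-2\pi^2t|w|^2}\cos(2\pi\langle w,x\rangle).
\end{equation}
This function is smooth, positive, and even, and $\partial_tf_t=\frac12\Delta f_t$. Moreover, $\e^{|x|^2/(2t)}f_t(x)$ is a positive combination of exponentials of linear forms, hence log-convex. Therefore
\begin{equation}\label{eq:hessian}
\nabla^2\log f_t\succeq-\frac1tI_n .
\end{equation}

\subsection{Rényi Entropy and Self-Similarity}

For $p>0$ with $p\neq1$, the Rényi entropy of a random variable with density $f$ is $h_p=\frac1{1-p}\log\int f^p$. We set $h_1=-\int f\log f$. Since $f_t$ is smooth and positive on a compact space, $h_p(X_t)$ is jointly continuous in $(p,t)\in(0,\infty)^2$.

For the self-similar process $W$, a direct computation gives
\begin{equation}\label{eq:tau}
h_p(W_t)=\frac n2\log\frac{2\pi t}{\tau(p)},\qquad\text{where}\quad\tau(p)=p^{1/(1-p)}\ \text{ and }\ \tau(1)=\frac1\e .
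\end{equation}
Thus $h_p(W_t)$ is constant on each curve $t=s\tau(p)$. At $p=2$ we have $\tau(2)=\frac12$ and $\int_\T f_{s/2}^2=f_s(0)$, so that
\begin{equation}\label{eq:endpoint}
h_2(X_{s\tau(2)})=-\log f_s(0)=\frac n2\log(2\pi s)-\log\theta_\Lambda(s).
\end{equation}

For $0<p<1$ we also use the constant
\begin{equation}\label{eq:cp}
c_p=\frac p{\tau(p)}=p^{-p/(1-p)} .
\end{equation}
The inequalities $1-p\leq\log(1/p)\leq(1-p)/p$ give $\e^p\leq c_p\leq\e$. Also $c_p\to1$ as $p\to0$, and $c_p\to\e$ as $p\to1$.

\section{Lattice Codes}\label{sec:codes}

\subsection{Definition and Existence}

\begin{definition}\label{def:code}
Fix $\sigma>0$ and $A>0$. A \emph{lattice code} of length $n$ consists of a shifted lattice $\Lambda+a\subset\R^n$ and a finite non-empty set $\code\subset\Lambda+a$ such that
\[
\frac1{|\code|}\sum_{x\in\code}|x|^2\leq nA\sigma^2 .
\]
Under lattice decoding, each codeword is recovered with probability $S_\Lambda(\sigma^2)$. We denote by $S^*(n,R)$ the supremum of this probability over all lattice codes of length $n$ with $|\code|\geq\e^{nR}$. The \emph{capacity of lattice decoding} is the supremum of the rates $R$ for which $S^*(n,R)\to1$ as $n\to\infty$.
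\end{definition}

The shaping region is arbitrary in this definition, and only the average energy is constrained. The next proposition is the construction of~\cite{Poltyrev,Loeliger}, carried out on $k$ of the $n$ coordinates. It is proved in Appendix~\ref{app:codes}. The resulting codes satisfy the energy constraint for each codeword, so our results also hold under that stronger constraint.

\begin{proposition}\label{prop:existence}
For all integers $2\leq k\leq n$ and all $u>0$, there is a lattice code of length $n$ with
\[
|\code|\geq\frac1k\Big(\frac{nA}{ku}\Big)^{k/2}
\qquad\text{and}\qquad
S_\Lambda(\sigma^2)\geq\Big(1-\frac1k\Big)^2\,\P(\chi_k^2\leq ku),
\]
where $\chi_k^2$ is a chi-square variable with $k$ degrees of freedom.
\end{proposition}

\subsection{Entropy of Random Lattice Points}

The function $C$ of \eqref{eq:C} is increasing and concave, and $AC'(A)\leq\frac12$. In particular,
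\begin{equation}\label{eq:Cgrowth}
C(\lambda A)\leq C(A)+\tfrac12\log\lambda\qquad\text{for }\lambda\geq1 .
\end{equation}
It appears when the Shannon entropy $H$ of a random lattice point is bounded by the theta series.

\begin{lemma}\label{lem:gibbs}
Let $U$ be a finitely supported random vector in $\Lambda+a$. For every $s>0$,
\[
H(U)\leq\log\theta_\Lambda(s)+\sum_{j=1}^nC\Big(\frac{\e\,\E[U_j^2]}s\Big).
\]
\end{lemma}

\begin{proof}
Let $r_j=\max\{s,\E[U_j^2]\}$ and $K=\operatorname{diag}(r_1,\dots,r_n)$. Gibbs' inequality gives
\[
H(U)\leq\log\Theta+\sum_{j=1}^n\frac{\E[U_j^2]}{2r_j},
\qquad\text{where}\quad
\Theta=\sum_{x\in\Lambda+a}\e^{-\langle x,K^{-1}x\rangle/2}.
\]
By Poisson summation, the bound $K\succeq sI_n$, and \eqref{eq:density},
\[
\Theta=\frac{\sqrt{\det(2\pi K)}}{\det\Lambda}\sum_{w\in\Lambda^*}\e^{-2\pi^2\langle w,Kw\rangle}\cos(2\pi\langle w,a\rangle)
\leq\sqrt{\det(2\pi K)}\,f_s(0)=\theta_\Lambda(s)\prod_{j=1}^n\sqrt{\frac{r_j}s}.
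\]
Finally, $\frac12\log(r_j/s)+\E[U_j^2]/(2r_j)=C(\e\,\E[U_j^2]/s)$, for either possible value of $r_j$.
\end{proof}

To obtain the converse from Lemma~\ref{lem:gibbs}, we must show that $\theta_\Lambda(s)$ is subexponential for $s$ close to $\e\sigma^2$ whenever $\Lambda$ is decodable at noise variance $\sigma^2$. This is done in the next section.

\section{Entropy of the Wrapped Wiener Process}\label{sec:main}

We prove the monotonicity theorem in Section~\ref{sec:monotone} and deduce the bound on the theta series in Section~\ref{sec:theta}.

\subsection{A Monotonicity Theorem for the Rényi Entropy}\label{sec:monotone}

\begin{theorem}\label{theo:monotone}
For every lattice $\Lambda\subset\R^n$ and every $s>0$, the function $p\mapsto h_p(X_{s\tau(p)})$ is non-decreasing on $(0,2]$. In particular, for all $0<p\leq2$,
\begin{equation}\label{eq:main}
h_p(X_{s\tau(p)})\leq-\log f_s(0)=\frac n2\log(2\pi s)-\log\theta_\Lambda(s).
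\end{equation}
\end{theorem}

The proof uses the following bound on the correlation between a random vector and a noisy observation of it. We call a density $\e^{-\phi}$ on $\R^n$ \emph{$\kappa$-log-concave} if $\phi$ is smooth and $\nabla^2\phi\succeq\kappa I_n$.

\begin{lemma}\label{lem:noise}
Let $\kappa,\rho>0$. Let $U$ have a $\kappa$-log-concave density, and let $Y=U+\rho G$, where $G$ is a standard Gaussian vector independent of $U$. If $b:\R^n\to\R^n$ is bounded and measurable with $\E[b(U)]=0$, then
\[
\E\big|\E[b(U)\mid Y]\big|^2\leq\frac{\E|b(U)|^2}{1+\kappa\rho^2}.
\]
\end{lemma}

This is a case of the strong data processing inequality of Klartag and Ordentlich~\cite{KO}. A short proof is included in Appendix~\ref{app:main}. We use it to establish a logarithmic Sobolev inequality for the powers of $f_t$.

\begin{proposition}\label{prop:lsi}
Let $t>0$ and $0<p\leq2$. Set $N=\int_\T f_t^p$, $\nu=f_t^p/N$, and $J=\int_\T|\nabla\log f_t|^2\,\nu$. Then
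\begin{equation}\label{eq:lsi}
\KL(\nu\,\|\,f_t):=\int_\T\nu\log\frac\nu{f_t}\leq\frac t2\,(1-p+p\log p)\,J .
\end{equation}
\end{proposition}

\begin{proof}
Both sides vanish for $p=1$, so we assume $p\neq1$. Let
\[
g=\frac{f_t^{p-1}}N\qquad\text{and}\qquad b=\nabla\log g=(p-1)\nabla\log f_t .
\]
These functions are smooth and periodic, and $g$ is bounded away from zero. Since $\E[g(W_t)]=\int_\T gf_t=1$, we can define a probability measure by $\mathrm d\Q=g(W_t)\rd\P$. Under $\Q$, the variable $X_t$ has density $\nu$, and hence
\begin{equation}\label{eq:bJ}
\E_\Q|b(W_t)|^2=(1-p)^2J .
\end{equation}

\smallskip\noindent\emph{Step 1: a representation of the divergence.}
We use the classical formula of Föllmer (see~\cite{Lehec}), whose derivation we recall. For $0\leq u\leq t$, let $g_u(x)=\E[g(x+W_{t-u})]$. Then $\partial_ug_u+\frac12\Delta g_u=0$, so that
\[
\frac{\mathrm d}{\mathrm du}\E\big[(g_u\log g_u)(W_u)\big]=\frac12\,\E\Big[\frac{|\nabla g_u|^2}{g_u}(W_u)\Big]=\frac12\,\E_\Q\big|\nabla\log g_u(W_u)\big|^2 .
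\]
The expectation on the left equals $0$ at $u=0$, because $g_0(0)=1$, and equals $\KL(\nu\,\|\,f_t)$ at $u=t$. Moreover, $\nabla g_u(W_u)=\E[g(W_t)b(W_t)\mid W_u]$, so Bayes' formula gives $\nabla\log g_u(W_u)=\E_\Q[b(W_t)\mid W_u]$. Therefore
\begin{equation}\label{eq:follmer}
\KL(\nu\,\|\,f_t)=\frac12\int_0^t\E_\Q\big|\E_\Q[b(W_t)\mid W_u]\big|^2\rd u .
\end{equation}

\smallskip\noindent\emph{Step 2: a decomposition into symmetric log-concave measures.}
Under $\Q$, the density of $W_t$ on $\R^n$ is $\gamma_tg$. We write $f_t^{p-1}=f_t\cdot f_t^{p-2}$ and expand the first factor by \eqref{eq:density}. This gives
\begin{equation}\label{eq:decomposition}
\gamma_t(z)g(z)=\sum_{v\in\Lambda}q_v(z),\qquad\text{where}\quad q_v(z)=\frac1N\,\gamma_t(z)\,\gamma_t(z-v)\,f_t(z)^{p-2}.
\end{equation}
The components $q_v$ have two properties. First, by \eqref{eq:hessian} and because $p\leq2$,
\[
-\nabla^2\log q_v=\frac2tI_n+(2-p)\nabla^2\log f_t\succeq\frac2tI_n-\frac{2-p}tI_n=\frac ptI_n .
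\]
Thus $q_v$, once normalized, is $(p/t)$-log-concave. Second, $f_t$ is even and $\Lambda$-periodic, so
\[
q_v(v-z)=q_v(z)\qquad\text{and}\qquad b(v-z)=-b(z).
\]
It follows that $\int_{\R^n}b\,q_v=0$ for every $v\in\Lambda$.

\smallskip\noindent\emph{Step 3: conclusion.}
Fix $0<u<t$. The conditional law of $W_u$ given $W_t$ is the same under $\Q$ as under $\P$, namely that of a Brownian bridge. Hence
\[
Y:=\frac tuW_u=W_t+\rho G,\qquad\rho^2=\frac{t(t-u)}u,
\]
where, under $\Q$, the vector $G$ is standard Gaussian and independent of $W_t$. Enlarge the probability space by a $\Lambda$-valued variable $V$ such that $(V,W_t)$ has joint density $q_v(z)$ and is independent of $G$. This is possible by \eqref{eq:decomposition}.

By Step 2, Lemma~\ref{lem:noise} applies conditionally on $V$, with $\kappa=p/t$. Together with Jensen's inequality, it gives
\[
\E_\Q\big|\E_\Q[b(W_t)\mid Y]\big|^2
\leq\E_\Q\big|\E_\Q[b(W_t)\mid Y,V]\big|^2
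\leq\frac u{u+p(t-u)}\,\E_\Q|b(W_t)|^2 .
\]
We insert this bound into \eqref{eq:follmer}. Since
\[
\int_0^t\frac{u\rd u}{u+p(t-u)}=t\,\frac{1-p+p\log p}{(1-p)^2},
\]
the claim follows from \eqref{eq:bJ}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:monotone}]
Let $p\neq1$, and keep the notation of Proposition~\ref{prop:lsi}. Differentiating $h_p(X_t)=\frac{\log N}{1-p}$ in $p$ gives
\[
\partial_ph_p(X_t)=\frac{\log N+(1-p)\int_\T\nu\log f_t}{(1-p)^2}=-\frac{\KL(\nu\,\|\,f_t)}{(1-p)^2}.
\]
The heat equation and an integration by parts on $\T$ give
\[
\partial_th_p(X_t)=\frac p{2(1-p)N}\int_\T f_t^{p-1}\Delta f_t=\frac p2\,J .
\]
We also have
\[
\frac{\tau'(p)}{\tau(p)}=\frac{1-p+p\log p}{p(1-p)^2}.
\]
Along the curve $t=s\tau(p)$, we therefore find
\[
\frac{\mathrm d}{\mathrm dp}h_p(X_{s\tau(p)})=\frac1{(1-p)^2}\Big(\frac t2(1-p+p\log p)J-\KL(\nu\,\|\,f_t)\Big),
\]
which is non-negative for $p\leq 2$ by \eqref{eq:lsi}. The function is thus non-decreasing on $(0,1)$ and on $(1,2]$, and it is continuous at $1$. Comparing with its value \eqref{eq:endpoint} at $p=2$ yields \eqref{eq:main}.
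\end{proof}

\begin{example}
For $p=1$, inequality \eqref{eq:main} reads
\[
h_1(W_t)-h_1(X_t)\geq\log\theta_\Lambda(\e t).
\]
The left-hand side is the discrete entropy of $W_t$ given $W_t\bmod\Lambda$, that is, the uncertainty about the transmitted lattice point that remains after observing the channel output.
\end{example}

\subsection{An Upper Bound on the Theta Series}\label{sec:theta}

For $p<1$, the entropy of $X_t$ is bounded below in terms of the success probability. The step is the one used in Arimoto's strong converse~\cite{Arimoto}: a sum is bounded below by its largest term.

\begin{corollary}\label{cor:theta}
For every lattice $\Lambda$, every $\sigma>0$, and every $0<p<1$,
\begin{equation}\label{eq:theta}
\theta_\Lambda(c_p\sigma^2)\leq S_\Lambda(\sigma^2)^{-1/(1-p)} .
\end{equation}
\end{corollary}

\begin{proof}
Let $t=p\sigma^2$ and $s=c_p\sigma^2$, so that $t=s\tau(p)$. The cell $\Vor$ is a fundamental domain up to a null set, $f_t\geq\gamma_t$, and $\gamma_t^p$ is proportional to $\gamma_{\sigma^2}$. Hence
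\[
\int_\T f_t^p\geq\int_\Vor\gamma_t^p=S_\Lambda(\sigma^2)\int_{\R^n}\gamma_t^p .
\]
By \eqref{eq:tau}, this means that
\begin{equation}\label{eq:lower}
h_p(X_{s\tau(p)})\geq\frac n2\log(2\pi s)+\frac{\log S_\Lambda(\sigma^2)}{1-p}.
\end{equation}
Comparing \eqref{eq:lower} with \eqref{eq:main} proves the claim.
\end{proof}

\begin{remark}[Small times and optimality of the time change]
Fix $\Lambda$ and let $s\to0$. Then $\theta_\Lambda(s)\to1$ and $S_\Lambda(s/c_p)\to1$. By \eqref{eq:main}, \eqref{eq:lower}, and the monotonicity in $p$,
\[
h_p(X_t)=\frac n2\log t+h_p(W_1)+o(1)\qquad\text{as }t\to0,\text{ for all }0<p\leq2 .
\]
This is the analogue on the torus of the small-time expansion of~\cite{FFH}, with Blumenthal--Getoor index $2$. Suppose now that $0<p<q\leq2$ and that $h_p(X_{rt})\leq h_q(X_t)$ for all small $t$. The expansion forces $r\leq\tau(p)/\tau(q)$. The time change in Theorem~\ref{theo:monotone} therefore cannot be improved for any lattice.
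\end{remark}

\section{Applications}\label{sec:applications}

We settle the lattice decoding problem in Section~\ref{sec:capacity} and turn to mixing in Section~\ref{sec:mixing}.

\subsection{Gaussian Channels}\label{sec:capacity}

\subsubsection*{The Scalar Channel}

\begin{theorem}\label{theo:capacity}
For every $A>0$, the capacity of lattice decoding is $C(A)$. More precisely:
\begin{enumerate}
\item Every lattice code of length $n$, with $\ell=-\log S_\Lambda(\sigma^2)$, satisfies
\begin{equation}\label{eq:converse}
\log|\code|\leq nC\Big(\frac{\e A}{c_p}\Big)+\frac\ell{1-p}\qquad\text{for all }0<p<1 .
\end{equation}
In particular, $\log|\code|\leq nC(A)+\sqrt{2n\ell}+\ell$.
\item If $R<C(A)$, then $S^*(n,R)\to1$.
\item If $R>C(A)$, then
\begin{equation}\label{eq:exponent}
\lim_{n\to\infty}-\frac1n\log S^*(n,R)=\max_{0<p<1}\,(1-p)\Big(R-C\Big(\frac{\e A}{c_p}\Big)\Big)>0 .
\end{equation}
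\end{enumerate}
\end{theorem}

\begin{proof}
1. Apply Lemma~\ref{lem:gibbs} with $U$ uniform on $\code$ and $s=c_p\sigma^2$. Since $C$ is concave and increasing, the sum over $j$ is at most $nC(\e A/c_p)$. By Corollary~\ref{cor:theta}, $\log\theta_\Lambda(s)\leq\ell/(1-p)$. This proves \eqref{eq:converse}.

Since $1\leq\e/c_p\leq\e^{1-p}$, inequality \eqref{eq:Cgrowth} then gives
\[
\log|\code|\leq nC(A)+\frac{n(1-p)}2+\frac\ell{1-p}.
\]
We have $\ell>0$, and we choose $1-p=y/(1+y)$ with $y=\sqrt{2\ell/n}$. The last two terms add up to at most $ny/2+\ell/y+\ell=\sqrt{2n\ell}+\ell$.

\smallskip
2. For $0<\alpha\leq1$ and $u>0$, Proposition~\ref{prop:existence} with $k=\lceil\alpha n\rceil$ provides codes such that
\begin{equation}\label{eq:rate}
\liminf_{n\to\infty}\frac1n\log|\code|\geq\frac\alpha2\log\frac A{\alpha u}.
\end{equation}
If $u>1$, their success probability tends to $1$ by the law of large numbers. Take $\alpha=\min\{1,A/\e\}$. As $u\downarrow1$, the right-hand side of \eqref{eq:rate} tends to $C(A)$.

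\smallskip
3. By \eqref{eq:converse}, for every $n$ and every $p\in(0,1)$,
\begin{equation}\label{eq:exponentlower}
-\frac1n\log S^*(n,R)\geq(1-p)\big(R-C(\e A/c_p)\big).
\end{equation}
We show that one value of $p$ makes this bound asymptotically tight. Set
\[
\alpha_p=\min\Big\{1,\frac A{c_p}\Big\}\qquad\text{and}\qquad R_p=\frac{\alpha_p}2\log\frac A{\alpha_pp}.
\]
The function $p\mapsto R_p$ is continuous on $(0,1)$. It tends to $\infty$ as $p\to0$ and to $C(A)$ as $p\to1$. We can thus fix $p$ with $R_p=R$.

Use the codes of \eqref{eq:rate} with $\alpha=\alpha_p$ and $u<p$. Their rate exceeds $R$ for large $n$. By Cramér's theorem, $-\frac1k\log\P(\chi_k^2\leq ku)\to\frac12(u-1-\log u)$. Letting $u\uparrow p$, we obtain
\begin{equation}\label{eq:exponentupper}
\limsup_{n\to\infty}-\frac1n\log S^*(n,R)\leq\frac{\alpha_p}2(p-1-\log p).
\end{equation}
On the other hand, $C(\e A/c_p)=\frac{\alpha_p}2\log\frac{\e A}{\alpha_pc_p}$, as one checks for $A\geq c_p$ and for $A<c_p$. Since $(1-p)\log(c_p/p)=-\log p$,
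\[
(1-p)\big(R_p-C(\e A/c_p)\big)=\frac{\alpha_p}2(1-p)\log\frac{c_p}{\e p}=\frac{\alpha_p}2(p-1-\log p)>0 .
\]
The bounds \eqref{eq:exponentlower} and \eqref{eq:exponentupper} therefore coincide for this $p$, which proves \eqref{eq:exponent}.
\end{proof}

\begin{remark}
The constant $c_p$ in \eqref{eq:theta} is optimal for each $p\in(0,1)$. Indeed, a larger constant would strictly improve \eqref{eq:exponentlower} at the rate $R_p$, contradicting \eqref{eq:exponentupper}.
\end{remark}

\subsubsection*{Parallel Channels}

Consider $d$ channels with gains $\beta_1,\dots,\beta_d>0$, each used $n$ times. The receiver observes $Bx+Z$ in $\R^{nd}$, where $B=\operatorname{diag}(\beta_1I_n,\dots,\beta_dI_n)$ and $Z\sim\mathcal N(0,\sigma^2I_{nd})$. The code is a finite subset of $\Lambda+a\subset\R^{nd}$ with average energy at most $nA\sigma^2$, and its rate is $\frac1n\log|\code|$. The decoder returns the nearest point of $B(\Lambda+a)$. The lattice may couple the channels in any way.

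\begin{corollary}
The capacity of lattice decoding for these channels is
\[
C_{\mathrm{par}}=\max\Big\{\sum_{i=1}^dC(\beta_i^2A_i):A_i\geq0,\ \sum_{i=1}^dA_i\leq A\Big\}.
\]
\end{corollary}

\begin{proof}
Direct sums of scalar codes achieve every smaller rate. For the converse, let $nA_i\sigma^2$ be the average energy spent on channel $i$, and let $\ell=-\log S_{B\Lambda}(\sigma^2)$. We apply Lemma~\ref{lem:gibbs} and Corollary~\ref{cor:theta} to the lattice $B\Lambda$, with $U$ uniform on $B\code$ and $s=c_p\sigma^2$. Concavity within each channel and \eqref{eq:Cgrowth} give
\[
\frac1n\log|\code|\leq C_{\mathrm{par}}+\frac{d(1-p)}2+\frac\ell{n(1-p)} .
\]
For codes with success probability tending to $1$, let $n\to\infty$ and then $p\to1$.
\end{proof}

\subsection{Mixing on Flat Tori}\label{sec:mixing}

Let $m$ be the uniform probability measure on $\T$, and let $F_t=(\det\Lambda)f_t$ be the density of $X_t$ with respect to $m$. We consider the distances
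\[
d_\TV(t)=\frac12\int_\T|F_t-1|\rd m
\qquad\text{and}\qquad
d_\infty(t)=\sup_\T|F_t-1|=\sum_{w\in\Lambda^*\setminus\{0\}}\e^{-2\pi^2t|w|^2},
\]
where the last equality follows from \eqref{eq:density}. The squared $L^2$ distance at time $t$ is $d_\infty(2t)$.

\begin{theorem}\label{theo:mixing}
For every lattice, every $t>0$, and every $0<p<1$,
\begin{equation}\label{eq:mixing}
1+d_\infty(\e t/p)\leq\big(1-d_\TV(t)\big)^{-1/(1-p)} .
\end{equation}
The constant $\e$ is optimal: for each $0<c<\e$, there are $t>0$ and lattices $\Lambda_n\subset\R^n$ for which $d_\TV(t)\to0$ and $d_\infty(ct)\to\infty$.
\end{theorem}

\begin{proof}
Since $F_t^p\geq\min\{F_t,1\}$, we have
\[
h_p(X_t)=\log\det\Lambda+\frac1{1-p}\log\int_\T F_t^p\rd m\geq\log\det\Lambda+\frac{\log(1-d_\TV(t))}{1-p}.
\]
By \eqref{eq:main} with $s=t/\tau(p)$, we also have $h_p(X_t)\leq\log\det\Lambda-\log(1+d_\infty(s))$. As $s=c_pt/p\leq\e t/p$ and $d_\infty$ is decreasing, \eqref{eq:mixing} follows. The examples showing optimality are given in Appendix~\ref{app:applications}.
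\end{proof}

\begin{remark}[Mixing times]
For $\varepsilon,\delta\in(0,1)$, let $t_\TV(\varepsilon)$ and $t_\infty(\delta)$ be the first times at which $d_\TV\leq\varepsilon$ and $d_\infty\leq\delta$. Let $\lambda=2\pi^2\min_{w\in\Lambda^*\setminus\{0\}}|w|^2$ be the spectral gap. Since $d_\infty(s+r)\leq\e^{-\lambda r}d_\infty(s)$, inequality \eqref{eq:mixing} yields
\[
t_\infty(\delta)\leq\frac\e p\,t_\TV(\varepsilon)+\frac1\lambda\Big(\frac1{1-p}\log\frac1{1-\varepsilon}+\log\frac1\delta\Big).
\]
Hence $t_\infty(\delta)\leq(\e+o(1))\,t_\TV(\varepsilon)$ along any sequence of tori with $\lambda\,t_\TV(\varepsilon)\to\infty$. The corresponding constant for the $L^2$ mixing time, which is the one in~\cite[Problem 11]{SC}, is $\e/2$.
\end{remark}

\section{Discussion and Conclusion}\label{sec:discussion}

\subsection{The Two Regimes of Lattice Decoding}

For $A\geq\e$, the volume computation behind Loeliger's conjecture gives the right answer. For $A<\e$, it is optimal to use only a fraction $A/\e$ of the coordinates, each at signal-to-noise ratio $\e$. Table~\ref{tab:rates} compares the result with the earlier bounds.

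The loss relative to Shannon's capacity vanishes as $A\to\infty$, but it is substantial at low power. Since $\sup_AC(A)/A=1/(2\e)$, the minimum energy per bit under lattice decoding is exactly $\e$ times Shannon's minimum, a gap of about $4.34$ dB. No choice of lattice or shaping region avoids this gap, so a change of decoder such as the rescaling in~\cite{EZ} is necessary to close it.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|ccc}
 & Conjectured capacity & Capacity & Shannon's bound\\ \hline
$0<A<\e$ & $\max\{0,\frac12\log A\}$ & $A/(2\e)$ & $\frac12\log(1+A)$\\
$A\geq\e$ & $\frac12\log A$ & $\frac12\log A$ & $\frac12\log(1+A)$
\end{tabular}
\caption{Rates of lattice decoding on the Gaussian channel, in nats per channel use.}
\label{tab:rates}
\end{table}

\subsection{Future Directions}

\noindent\emph{Rates below capacity.} Our converse describes the success probability above capacity. It does not give the error exponent below capacity, nor the exact coefficient of $\sqrt n$ at a fixed error probability.

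\medskip\noindent\emph{Other Lévy noises.} The local limit of a wrapped stable process is again self-similar, so the analogue of the time change $\tau$ is well defined. Proposition~\ref{prop:lsi}, however, relies on the Brownian bridge and on \eqref{eq:hessian}. We do not know the limits of lattice decoding for noises of Blumenthal--Getoor index below $2$.

\medskip\noindent\emph{Curved spaces.} The decomposition \eqref{eq:decomposition} uses the point reflections of the torus. It is natural to ask whether Theorem~\ref{theo:monotone} holds, with the same time change, on compact symmetric spaces.

\appendix

\section{Deferred Proof from Section~\ref{sec:codes}}\label{app:codes}

\begin{proof}[Proof of Proposition~\ref{prop:existence}]
We first work in $\R^k$. Let $\mu$ be the law $\mathcal N(0,\sigma^2I_k)$, and let $B$ and $B'$ be the centered balls of radii $\sigma\sqrt{ku}$ and $\sigma\sqrt{nA}$. The function $\varphi(v)=\mu(B\cap(B+v))$ is continuous and compactly supported, with integral $\mu(B)\vol(B)$. By \eqref{eq:siegel}, there is a lattice $\Lambda_0\subset\R^k$ of covolume $k\vol(B)$ such that
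\[
\sum_{v\in\Lambda_0\setminus\{0\}}\varphi(v)\leq\frac{\mu(B)}k .
\]
If $z\in B$ lies outside the Voronoi cell of $\Lambda_0$, then $|z-v|<|z|$ for some non-zero $v\in\Lambda_0$, and so $z\in B\cap(B+v)$. Therefore
\[
S_{\Lambda_0}(\sigma^2)\geq\Big(1-\frac1k\Big)\mu(B)=\Big(1-\frac1k\Big)\P(\chi_k^2\leq ku).
\]
The average of $|(\Lambda_0+a_0)\cap B'|$ over $a_0\in\R^k/\Lambda_0$ is
\[
\frac{\vol(B')}{k\vol(B)}=\frac1k\Big(\frac{nA}{ku}\Big)^{k/2},
\]
and we fix $a_0$ for which the count is at least this average.

If $k=n$, the set $(\Lambda_0+a_0)\cap B'$ is the desired code. Otherwise, take $\Lambda=\Lambda_0\oplus L\Z^{n-k}$, $a=(a_0,0)$, and $\code=((\Lambda_0+a_0)\cap B')\times\{0\}$. The Voronoi cell of $\Lambda$ is the product of the two Voronoi cells, so $S_\Lambda(\sigma^2)\geq(1-1/k)S_{\Lambda_0}(\sigma^2)$ for $L$ large enough.
\end{proof}

\section{Deferred Proof from Section~\ref{sec:main}}\label{app:main}

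\begin{proof}[Proof of Lemma~\ref{lem:noise}]
By summing over coordinates, we may assume that $b$ is real-valued. Let $\psi(y)=\E[b(U)\mid Y=y]$ and $\Psi(x)=\E[\psi(x+\rho G)]$. Both functions are bounded, and $\E[\Psi(U)]=\E[\psi(Y)]=0$. The function $\Psi$ is smooth, with
\[
\nabla\Psi(x)=\frac1\rho\,\E\big[(\psi(x+\rho G)-\Psi(x))\,G\big].
\]
Taking the inner product with a unit vector and applying the Cauchy--Schwarz inequality, we get $|\nabla\Psi(x)|^2\leq\rho^{-2}\Var(\psi(x+\rho G))$.

A $\kappa$-log-concave law satisfies the Poincaré inequality $\Var(\Psi(U))\leq\kappa^{-1}\E|\nabla\Psi(U)|^2$, by~\cite[Theorem 4.1]{BL}. Consequently,
\[
\E[\Psi(U)^2]\leq\frac1{\kappa\rho^2}\,\E\big[\Var(\psi(Y)\mid U)\big]=\frac{\E[\psi(Y)^2]-\E[\Psi(U)^2]}{\kappa\rho^2},
\]
that is, $\E[\Psi(U)^2]\leq\E[\psi(Y)^2]/(1+\kappa\rho^2)$. Finally,
\[
\E[\psi(Y)^2]=\E[b(U)\psi(Y)]=\E[b(U)\Psi(U)]\leq\Big(\frac{\E[b(U)^2]\,\E[\psi(Y)^2]}{1+\kappa\rho^2}\Big)^{1/2},
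\]
which gives the claim.
\end{proof}

\section{Deferred Proof from Section~\ref{sec:applications}}\label{app:applications}

\begin{proof}[Proof of the optimality statement in Theorem~\ref{theo:mixing}]
We use random lattices and a truncation, as in~\cite{DDRT}. Fix $t$ with $\frac1{2\pi\e}<t<\frac1{2\pi c}$. For every lattice of covolume $1$ in $\R^n$,
\[
1+d_\infty(ct)=f_{ct}(0)\geq(2\pi ct)^{-n/2},
\]
and this lower bound tends to infinity. It remains to find such lattices with $d_\TV(t)\to0$.

Fix $0<\delta<\frac12\log(2\pi\e t)$. Let $\varphi=\gamma_t\mathbf 1_{\{\gamma_t\leq\e^{-\delta n}\}}$ and $\eta_n=\int_{\R^n}\varphi$. By the law of large numbers, $-\frac1n\log\gamma_t(W_t)\to\frac12\log(2\pi\e t)$ in probability, so $\eta_n\to1$. The function $\varphi*\varphi$ is continuous and has integral $\eta_n^2$. By \eqref{eq:siegel}, there is a lattice $\Lambda_n$ of covolume $1$ with $\sum_{v\neq0}(\varphi*\varphi)(v)\leq\eta_n^2$.

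Let $\Phi(x)=\sum_{v\in\Lambda_n}\varphi(x-v)$. Then $\int_\T\Phi=\eta_n$ and, since $\varphi$ is even,
\[
\int_\T\Phi^2=\sum_{v\in\Lambda_n}(\varphi*\varphi)(v)\leq\int_{\R^n}\varphi^2+\eta_n^2\leq\e^{-\delta n}+\eta_n^2 .
\]
Hence $\int_\T|\Phi-\eta_n|\leq\e^{-\delta n/2}$. Since $\int_\T|f_t-\Phi|=1-\eta_n$, we conclude that
\[
2d_\TV(t)\leq\e^{-\delta n/2}+2(1-\eta_n)\longrightarrow0 .\qedhere
\]
\end{proof}

\end{document}
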